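\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
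\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Fib}{\mathrm{Fib}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\diag}{diag}

\title[The crystal groupoid and golden Hecke categories]{A quantum group from the crystal groupoid, and a fusion category for every simply laced Weyl group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Steinberg algebra of the crystal groupoid of $\SU(2)$ is the function algebra of a compact quantum group. Its coproduct involves the golden ratio $\varphi$, and its fusion rules come from an affine Iwahori--Hecke algebra with parameter $\varphi^2$. We then prove that, for every simply laced Coxeter group, the Hecke algebra at this parameter, with its standard basis, is the fusion ring of a rigid $C^*$-tensor category. In particular, each Weyl group of type $A$, $D$ or $E$ indexes the simple objects of a unitary fusion category, and the Bruhat order on the orbit space of the corresponding crystal groupoid gives the principal graph of a subfactor. The affine Weyl groups of these types, other than $\widetilde A_1$, give categories with property~(T).
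\end{abstract}

\maketitle

\section{Introduction}

Fix a compact, simply connected semisimple Lie group $K$. Matassa and Yuncken \cite{MY} proved that the quantised function algebras $\cO(K_q)$ have a limit $\cO(K_0)$ at $q=0$. Sims and Yuncken \cite{SY} identified this limit with the convolution algebra $C_c^\infty(\cG(K))$ of an ample groupoid, the \emph{crystal groupoid}. Its orbits are indexed by the Weyl group, and their closure relation is the Bruhat order.

The group law appears to be lost at $q=0$. The coproducts do have a limit, but it yields only a quantum semigroup \cite{GP,Dey}. Moreover, the Toeplitz algebra, which is the essential piece of the $C^*$-completion $C(\SU_0(2))$, carries no compact quantum group structure at all \cite{KS}. Our first result is that $\SU_0(2)$ is nevertheless a quantum group, for a different coproduct. Let $\varphi=(1+\sqrt5)/2$.

\begin{theorem*}[see Theorems~\ref{thm:qg} and~\ref{thm:fusion}]
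There is a compact quantum group $\GG$ with
\[
  \cO(\GG)=C_c^\infty(\cG(\SU(2)))\quad\text{and}\quad C(\GG)=C^*(\cG(\SU(2))).
\]
Its irreducible representations are two characters together with representations $u_n$ $(n\geq1)$ of dimension $n+2$ and quantum dimension $2\varphi^n$.
\end{theorem*}

This quantum group has polynomial growth and is not of Kac type, yet it contains no $q$-deformed Lie group with $0<q<1$. Its Hopf algebra is finitely generated and has Gelfand--Kirillov dimension $3$, but it is not noetherian. The latter answers a question from \cite{BG} in the negative.

The fusion rules of $\GG$ suggest a general pattern. For a Coxeter system $(W,S)$, let $\cR(W)$ be the ring with $\ZZ$-basis $(T_w)_{w\in W}$ and
\begin{equation}\label{eq:hecke}
  T_sT_w=\begin{cases}T_{sw}&\text{if }sw>w,\\ T_{sw}+T_w&\text{if }sw<w,\end{cases}\qquad s\in S.
\end{equation}
This is the Iwahori--Hecke algebra with relation $(T_s-v)(T_s+v^{-1})=0$ at $v=\varphi$. We call it the \emph{golden Hecke ring}. The representation ring of $\GG$ maps to $\cR(W)$ when $W$ is the affine Weyl group of $\SU(2)$, see Remark~\ref{rmk:bridge}. We ask for which $W$ the golden Hecke ring is itself a representation ring. Call $(W,S)$ \emph{simply laced} if the order $m_{st}$ of $st$ is $2$, $3$ or $\infty$ for all distinct $s,t\in S$. The next theorem is our main result.

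\begin{theorem*}[see Theorem~\ref{thm:main}]
For every simply laced Coxeter system $(W,S)$ there is a rigid $C^*$-tensor category $\cH(W)$ whose simple objects $T_w$ are indexed by $W$, have dimension $\varphi^{\ell(w)}$, and obey the fusion rules \eqref{eq:hecke}. In particular, for every Weyl group $W$ of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$ there is a unitary fusion category of rank $|W|$ with these fusion rules.
\end{theorem*}

Finding unitary fusion categories beyond those built from finite groups and from quantum groups at roots of unity is a central problem of subfactor theory. The classical examples are the sporadic ones of \cite{AH,BMPS} and Izumi's quadratic categories \cite{Izumi}. The categories $\cH(W)$ are of a different kind. They have no nontrivial invertible objects or gradings, and their fusion subcategories are the standard parabolic ones.

The closest earlier work concerns $|S|\leq2$. Type $A_1$ is the Fibonacci category $\Fib$, and $m_{st}=\infty$ is the free product $\Fib*\Fib$, \emph{cf.}\ \cite{BJ}. Type $A_2$ arises from the third Bisch--Haagerup subfactor of index $3+\sqrt5$, which was constructed by Izumi; see \cite{IMP,Liu}. Liu's classification \cite{Liu} excludes finite $m_{st}\geq4$, so the hypothesis on $W$ cannot be dropped. Edie-Michell \cite{EM} classified the finite unitary quotients of $\Fib^{*N}$ that have a cyclic symmetry, and found only products of types $A_1$ and $A_2$. We know of no earlier construction for an irreducible Weyl group of rank at least three. Our proof uses none of these results.

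We give two applications. If $K$ is simply laced with maximal torus $T$, there is a subfactor of index $\varphi^{\dim K/T}$ whose principal graph records the closure relation among the orbits of $\cG(K)$ (Corollary~\ref{cor:subfactor}). For an irreducible affine Weyl group with all $m_{st}\in\{2,3\}$, the category $\cH(W)$ has property~(T) (Corollary~\ref{cor:T}).

The construction combines two old ideas. One is the existence proof for Hecke algebras by commuting left and right operators, see \cite[\S7.1--7.3]{Hum}. The other is Ocneanu's notion of flatness for a connection \cite{Ocn}. We realise $\cH(W)$ inside the commutant of the right multiplications. Each braid relation then reduces to the flatness of one explicit vector, which can be checked in a dihedral group.

Two questions are left open. We do not know whether $\cO(K_0)$ is a Hopf algebra when $K$ is simple of higher rank. We also do not determine the Drinfeld centres or Morita classes of the categories $\cH(W)$.

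\medskip

In Section~\ref{sec:qg} we construct $\GG$ and find its representations. In Section~\ref{sec:hecke}, whose proofs are independent of Section~\ref{sec:qg}, we construct $\cH(W)$. Section~\ref{sec:structure} contains the structure theory and the applications.

\subsection*{A.I. disclosure}
The results, proofs and text of this article were produced by an A.I. system.

\subsection*{Conventions and notation}
The set $\NN$ contains $0$. We put $\theta=\varphi^{-1/2}$, so that
\[
  \theta^2+\theta^4=1 .
\]
Coxeter systems have finitely many generators, and $\ell$ is the length function. For compact quantum groups and $C^*$-tensor categories we follow \cite{NT}.

\section{The crystal algebra of \texorpdfstring{$\SU(2)$}{SU(2)} as a quantum group}
\label{sec:qg}

\subsection{Generators and relations}

By \cite[\S2.7]{SY}, the groupoid $\cG(\SU(2))$ consists of the isolated points $(m,k,n)\in\NN\times\ZZ\times\NN$ and the limit points $(\infty,k,\infty)=\lim_n(n+k,k,n)$. Write $\cO=C_c^\infty(\cG(\SU(2)))$. Let $V$ and $\gamma$ be the indicator functions of $\{(n+1,1,n)\mid n\in\NN\cup\{\infty\}\}$ and $\{(0,1,0)\}$, and put $p=1-VV^*$. Then
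\begin{equation}\label{eq:rel}
  V^*V=1,\qquad \gamma V=\gamma^*V=0,\qquad \gamma^*\gamma=\gamma\gamma^*=p .
\end{equation}
Interpret $\gamma^0$ as $p$ and $\gamma^{-k}$ as $\gamma^{*k}$. The elements $V^n$, $V^{*(n+1)}$ and $V^m\gamma^kV^{*n}$, for $m,n\in\NN$ and $k\in\ZZ$, form a basis of $\cO$. They also span any unital $*$-algebra generated by elements satisfying \eqref{eq:rel}. Hence \eqref{eq:rel} is a presentation of $\cO$. The enveloping $C^*$-algebra of $\cO$ is $C^*(\cG(\SU(2)))$.

For $x\in\TT$, let $\pi_x$ be the representation on $\ell^2(\NN)$ with
\[
  V\delta_n=\delta_{n+1},\qquad \gamma\delta_0=x\delta_0,\qquad \gamma\delta_n=0\quad(n\geq1).
\]
Evaluating on the basis above shows that the $\pi_x$ separate the points of $\cO$. Therefore the $\pi_x\otimes\pi_y$ separate the points of $\cO\otimes\cO$, and we may check identities in these representations.

\subsection{The coproduct}

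Put
\[
  \alpha=V(1-p),\qquad \beta=Vp,\qquad \eta=1-p-\varphi\,\beta\beta^* .
\]
In $\pi_x$, the operator $\alpha$ kills $\delta_0$ and shifts the other $\delta_n$, the operator $\beta$ sends $\delta_0$ to $\delta_1$ and kills the other $\delta_n$, and $\eta=\diag(0,-\theta^2,1,1,\ldots)$.

\begin{definition}
With rows and columns indexed by $1,0,-1$, let
\[
  u=\begin{pmatrix}
     \alpha&\beta&\gamma\\
     \theta\beta\gamma^*&\eta&\gamma\beta^*\\
     \theta^2\gamma^*&\theta\beta^*&\alpha^*
    \end{pmatrix}\in M_3(\cO).
\]
\end{definition}

The entries of $u$ generate $\cO$, since $V=\alpha+\beta$. They satisfy
\begin{equation}\label{eq:conj}
  u_{ij}^*=\theta^{\,j-i}u_{-i,-j}.
\end{equation}

\begin{lemma}\label{lem:unitary}
The matrix $u$ is unitary.
\end{lemma}

\begin{proof}
Write $[j,n]=e_j\otimes\delta_n\in\CC^3\otimes\ell^2(\NN)$. In $\pi_x$, the matrix $u$ acts by
\begin{align*}
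 [1,0]&\mapsto \bar x\,(\theta[0,1]+\theta^2[-1,0]), & [1,n]&\mapsto[1,n+1]\quad(n\geq1),\\
 [0,1]&\mapsto-\theta^2[0,1]+\theta[-1,0], & [0,n]&\mapsto[0,n]\quad(n\geq2),\\
 [0,0]&\mapsto[1,1], & [-1,n]&\mapsto[-1,n-1]\quad(n\geq2),\\
 [-1,0]&\mapsto x[1,0], & [-1,1]&\mapsto x[0,0].
\end{align*}
The images form an orthonormal basis.
\end{proof}

\begin{proposition}\label{prop:coproduct}
There is a unital $*$-homomorphism $\Delta:\cO\to\cO\otimes\cO$ with $\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj}$. The symmetry $g=1-2p$ satisfies $\Delta(g)=g\otimes g$.
\end{proposition}

\begin{proof}
Put $\tilde u_{ij}=\sum_ku_{ik}\otimes u_{kj}$. The first row of $\tilde u$ is
\begin{align*}
 \tilde\alpha&=\alpha\otimes\alpha+\theta\,\beta\otimes\beta\gamma^*+\theta^2\gamma\otimes\gamma^*,\\
 \tilde\beta&=\alpha\otimes\beta+\beta\otimes\eta+\theta\,\gamma\otimes\beta^*,\\
 \tilde\gamma&=\alpha\otimes\gamma+\beta\otimes\gamma\beta^*+\gamma\otimes\alpha^* .
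\end{align*}
We work in $\pi_x\otimes\pi_y$ and write $\ket{m,n}=\delta_m\otimes\delta_n$. Let $H$ be the closed span of the $\ket{m,n}$ with exactly one of $m,n$ equal to zero. The vectors
\[
  \zeta_0=\theta x\ket{0,0}-\theta^2\ket{1,1},\qquad
  \zeta_1=\bar y\,(\theta^2x\ket{0,0}+\theta\ket{1,1})
\]
are orthonormal. The operators $\tilde\beta$ and $\tilde\gamma$ vanish on $H^\perp$. On $H$ they act as follows.
\[
\begin{array}{c|ccc}
 &\ket{0,n}\ \ (n\geq2)&\ket{0,1}&\ket{m,0}\ \ (m\geq1)\\ \hline
 \tilde\beta&\ket{1,n}&\zeta_0&\ket{m+1,1}\\
 \tilde\gamma&x\ket{0,n-1}&y\ket{1,0}&y\ket{m+1,0}
\end{array}
\]
The operator $\tilde\alpha$ vanishes on $H$. It sends $\ket{0,0}$ to $\zeta_1$, and $\ket{m,n}$ to $\ket{m+1,n+1}$ for $m,n\geq1$.

Thus $\tilde\gamma$ is a unitary of $H$, extended by zero, and $\tilde V=\tilde\alpha+\tilde\beta$ is an isometry with range $H^\perp$. So $\tilde V$ and $\tilde\gamma$ satisfy \eqref{eq:rel}, and we can define $\Delta$ by $V\mapsto\tilde V$ and $\gamma\mapsto\tilde\gamma$. The element $\Delta(p)$ acts as the projection onto $H$, so it equals $p\otimes(1-p)+(1-p)\otimes p$. This gives $\Delta(g)=g\otimes g$, $\Delta(\alpha)=\tilde\alpha$ and $\Delta(\beta)=\tilde\beta$.

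The $\tilde u_{ij}$ also satisfy \eqref{eq:conj}, so only two entries remain to be checked:
\begin{align*}
 \tilde u_{0,-1}&=\theta\,\beta\gamma^*\otimes\gamma+\eta\otimes\gamma\beta^*+\gamma\beta^*\otimes\alpha^*,\\
 \tilde u_{0,0}&=\theta\,\beta\gamma^*\otimes\beta+\eta\otimes\eta+\theta\,\gamma\beta^*\otimes\beta^* .
\end{align*}
Both vanish on $H$. For $m,n\geq2$, they act on $H^\perp$ as follows.
\[
\begin{array}{c|ccc|cc}
 &\ket{1,n}&\zeta_0&\ket{m,1}&\zeta_1&\ket{m,n}\\ \hline
 \tilde u_{0,-1}&x\ket{0,n-1}&y\ket{1,0}&y\ket{m,0}&0&0\\
 \tilde u_{0,0}&-\theta^2\ket{1,n}&-\theta^2\zeta_0&-\theta^2\ket{m,1}&\zeta_1&\ket{m,n}
\end{array}
\]
Comparing the two tables gives $\tilde u_{0,-1}=\tilde\gamma\tilde\beta^*$ and $\tilde u_{0,0}=1-\Delta(p)-\varphi\tilde\beta\tilde\beta^*$, as required.
\end{proof}

\begin{theorem}\label{thm:qg}
The map $\Delta$ extends to $C^*(\cG(\SU(2)))$ and makes it a compact matrix quantum group $\GG$. The Hopf $*$-algebra of matrix coefficients of $\GG$ is $\cO$.
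\end{theorem}

\begin{proof}
The extension exists by universality. The matrix $u$ is unitary, and $(u_{ij}^*)$ is conjugate to $u$ by a scalar matrix, by \eqref{eq:conj}. So both are invertible. By Proposition~\ref{prop:coproduct}, this is a compact matrix quantum group in the sense of Woronowicz \cite{Wor}, see \cite[\S1.1 and \S1.6]{NT}. Its Hopf $*$-algebra is the $*$-algebra generated by the $u_{ij}$.
\end{proof}

The antipode is $\cS(u_{ij})=u_{ji}^*$, so \eqref{eq:conj} gives
\begin{equation}\label{eq:S2}
  \cS^2(u_{ij})=\varphi^{\,j-i}u_{ij}.
\end{equation}
The quotient of $\cO$ by the ideal generated by $p$ is $\CC[z^{\pm1}]$, where $u$ becomes $\diag(z,1,z^{-1})$. So $\GG$ contains the circle $\TT$.

\subsection{Representations}

Put $(\lambda_1,\lambda_0,\lambda_{-1})=(1,1,-1)$ and $(\mu_1,\mu_0,\mu_{-1})=(-1,1,1)$. By inspection, $gu_{ij}=\lambda_i\lambda_ju_{ij}$ and $u_{ij}g=\mu_i\mu_ju_{ij}$. Since $g^2=1$, it follows that $u_{ij}u_{kl}=0$ unless $\mu_i\lambda_k=\mu_j\lambda_l$. Therefore the words $i_1\ldots i_n$ with $\mu_{i_a}\lambda_{i_{a+1}}=-1$ for all $a<n$ span a subrepresentation $u_n$ of $u^{\otimes n}$. These are the $n+2$ words
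\begin{equation}\label{eq:words}
  1^n,\qquad (-1)^n,\qquad 1^k\,0\,(-1)^{n-1-k}\quad(0\leq k<n),
\end{equation}
where exponents denote repetition. In particular $u_1=u$.

\begin{theorem}\label{thm:fusion}
The irreducible representations of $\GG$ are $1$, $g$ and the $u_n$ with $n\geq1$. The quantum dimension of $u_n$ is $2\varphi^n$. We have $g\otimes u_n\cong u_n\cong u_n\otimes g$, and
\[
  u_1\otimes u_1\cong1\oplus g\oplus u_1\oplus u_2,\qquad
  u_1\otimes u_n\cong u_{n-1}\oplus u_n\oplus u_{n+1}\quad(n\geq2).
\]
\end{theorem}

\begin{proof}
The words \eqref{eq:words} have the distinct $\TT$-weights $n$, $-n$ and $2k-n+1$. So any self-intertwiner of $u_n$ is diagonal. The row of $u_n$ indexed by $1^n$ has entries $\alpha^n$, $\gamma^n$ and $\alpha^k\beta\gamma^{n-1-k}$, which are all nonzero. Hence $u_n$ is irreducible. By \eqref{eq:S2}, its quantum dimension is
\[
  \varphi^n+\varphi^{-n}+\frac{\varphi^n-\varphi^{-n}}{\varphi-\varphi^{-1}}=2\varphi^n .
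\]

The character of $u_n$ is $\chi_n=y_n+\alpha^{*n}$, where $y_0=1$ and $y_{n+1}=\alpha y_n+\eta\alpha^{*n}$. It satisfies $p\chi_n=0=\chi_np$ for $n\geq1$, which gives the fusion rules for $g$. Next, we have
\[
  \eta\alpha=\alpha,\qquad\alpha^*\eta=\alpha^*,\qquad\alpha^*\alpha=1-p,\qquad\eta^2+\alpha\alpha^*=\eta+1-p .
\]
So for $n\geq1$,
\begin{align*}
 \chi_1\chi_n-\chi_{n+1}
  &=\alpha\alpha^{*n}+(\eta+\alpha^*)(\alpha y_{n-1}+\eta\alpha^{*(n-1)})\\
  &=\chi_n+(1-p)(y_{n-1}+\alpha^{*(n-1)}).
\end{align*}
The last term is $2(1-p)=1+g$ if $n=1$, and is $\chi_{n-1}$ otherwise. Characters determine representations, so the fusion rules follow. Since $u$ is self-conjugate and generating, every irreducible representation occurs in a tensor power of $u$. Hence the list is complete.
\end{proof}

\begin{corollary}
The Hopf algebra $\cO$ is finitely generated and has Gelfand--Kirillov dimension $3$, but it is not noetherian. The quantum group $\GG$ is coamenable and not of Kac type. Each of its proper closed quantum subgroups is contained in $\TT$.
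\end{corollary}

\begin{proof}
For $n\geq2$, the products of at most $n$ entries of $u$ span a space of dimension $2+\sum_{k=1}^n(k+2)^2$. This gives the Gelfand--Kirillov dimension, and polynomial growth implies coamenability \cite{BV}. We have $V^*V=1\neq VV^*$, which is impossible in a noetherian ring. By \eqref{eq:S2}, $\GG$ is not of Kac type.

Let $I$ be a nonzero Hopf ideal, and take $0\neq a\in I$. Since the $\pi_x$ separate points, some $pV^{*m}aV^np$ is nonzero. So $I$ meets $p\cO p$, which is spanned by the $\gamma^k$. Now $I$ is invariant under $\cS^2$, and $\cS^2(\gamma^k)=\varphi^{-2k}\gamma^k$. Hence $I$ contains some $\gamma^k$, and therefore $p$.
\end{proof}

\begin{remark}\label{rmk:bridge}
Let $W=\langle s,t\mid s^2,t^2\rangle$ be the affine Weyl group of $\SU(2)$. By Theorem~\ref{thm:fusion},
\[
  1,g\mapsto T_e,\qquad u_n\mapsto\sum_{\ell(w)=n}T_w
\]
defines a homomorphism from the representation ring of $\GG$ to $\cR(W)$. The fusion rules of $\GG$ are those of the $\ZZ/2$-equivariantisation of $\Fib*\Fib$, and this is how we found the matrix $u$. Related categories appear in \cite{BJ,MPS}.
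\end{remark}

\section{The golden Hecke category}
\label{sec:hecke}

\subsection{Paths and flat morphisms}

For a set $X$, let $\cV(X)$ be the $C^*$-tensor category of Hilbert spaces $A=\bigoplus_{x,y\in X}A(x,y)$ whose rows $A(x,\cdot)$ and columns $A(\cdot,y)$ are finite-dimensional. The morphisms are the bounded graded operators, and
\[
  (A\otimes B)(x,z)=\bigoplus_yA(x,y)\otimes B(y,z).
\]
The unit $\one$ has $X$ as a basis, placed on the diagonal. We suppress the canonical associators.

A locally finite directed graph on $X$ defines an object with the edges as orthonormal basis. A tensor product of graphs then has the corresponding paths as orthonormal basis. Our graphs have no multiple edges, so we write a path as its sequence of vertices. A \emph{loop} is an edge from a vertex to itself.

\begin{definition}
Fix a family $(R_r)$ of objects of $\cV(X)$. Its \emph{commutant} is the following $C^*$-tensor category. An object is an $A\in\cV(X)$ together with unitaries $c_r^A:A\otimes R_r\to R_r\otimes A$. The morphisms from $A$ to $B$ are those $f$ in $\cV(X)$ which are \emph{flat}, meaning that
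\[
  c_r^B(f\otimes1)=(1\otimes f)\,c_r^A\qquad\text{for all }r .
\]
The tensor product is given by $c_r^{A\otimes B}=(c_r^A\otimes1)(1\otimes c_r^B)$, and $c_r^{\one}$ is the identity.
\end{definition}

\subsection{The Fibonacci graph}

Let $F$ be the graph on $\{0,1\}$ with edges $01$, $10$ and $11$. Define a unitary $c$ of $F\otimes F$ which fixes $010$, $011$ and $110$, and satisfies
\[
  c(101)=\theta^2\,101+\theta\,111,\qquad c(111)=\theta\,101-\theta^2\,111 .
\]
This is the usual associator of $\Fib$. It makes $F$ an object of the commutant of the one-element family $(F)$. Define $\iota:\one\to F\otimes F$ and $\nu:F\to F\otimes F$ by
\begin{gather*}
  \iota(0)=010,\qquad\iota(1)=\theta^2\,101+\theta\,111,\\
  \nu(01)=011,\qquad\nu(10)=110,\qquad\nu(11)=\theta\,101-\theta^2\,111 .
\end{gather*}

\begin{lemma}\label{lem:fib}
The maps $\iota$ and $\nu$ are flat isometries, and
\[
  \iota\iota^*+\nu\nu^*=1,\qquad(\iota^*\otimes1)(1\otimes\iota)=\theta^2=(1\otimes\iota^*)(\iota\otimes1).
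\]
\end{lemma}

\begin{proof}
The five vectors that define $\iota$ and $\nu$ form an orthonormal basis of $F\otimes F$. The identity $(\iota^*\otimes1)(1\otimes\iota)=\theta^2$ is immediate on each of the three edges, and the last identity is its adjoint.

Flatness is the pentagon equation of $\Fib$. Explicitly, put $\tilde c=(c\otimes1)(1\otimes c)$. Both $\tilde c\,(\iota\otimes1)$ and $1\otimes\iota$ act by
\[
  01\mapsto\theta^2\,0101+\theta\,0111,\qquad10\mapsto1010,\qquad11\mapsto\theta^2\,1101+\theta\,1111 .
\]
Both $\tilde c\,(\nu\otimes1)$ and $(1\otimes\nu)c$ act by
\begin{gather*}
  010\mapsto0110,\qquad011\mapsto\theta\,0101-\theta^2\,0111,\qquad110\mapsto1110,\\
  101\mapsto\theta^2\,1011+\theta^2\,1101-\theta^3\,1111,\qquad
  111\mapsto\theta\,1011-\theta^3\,1101+\theta^4\,1111 .
\end{gather*}
In each case the computation uses only $\theta^2+\theta^4=1$.
\end{proof}

The next four numbers will govern the braid relations:
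\begin{equation}\label{eq:kappa}
  \kappa_0=1,\qquad\kappa_2=\varphi^{1/2},\qquad\kappa_4=\varphi,\qquad\kappa_6=-\varphi^{1/2}.
\end{equation}

\begin{lemma}\label{lem:three}
Let $(k,n_0)$ be one of $(2,0)$, $(2,2)$ and $(3,3)$. Consider the map $\one\to F^{\otimes k}$ in which a closed path based at $i\in\{0,1\}$ and containing $n$ loops has coefficient $\varphi^{-i}\kappa_{n_0+n}$. This map is flat.
\end{lemma}

\begin{proof}
For $k=2$ we have $\kappa_{n_0+2}/\kappa_{n_0}=\varphi^{1/2}$, so the map is $\kappa_{n_0}\iota$. For $k=3$, the flat map $(\nu\otimes1)\iota$ is given by
\[
  0\mapsto0110,\qquad1\mapsto\theta^2\,1011+\theta^2\,1101-\theta^3\,1111 .
\]
Since $\kappa_6/\kappa_4=-\theta$, our map is $\kappa_4(\nu\otimes1)\iota$.
\end{proof}

\subsection{Left and right multiplication on a Coxeter group}

Let $(W,S)$ be a Coxeter system. For $J\subseteq S$, write $W_J$ for the subgroup generated by $J$. Each $w\in W$ factors uniquely as $w=vd$, where $v\in W_J$ and $d$ is the shortest element of $W_Jw$, and then $\ell(w)=\ell(v)+\ell(d)$; see \cite[\S2.4]{BB}. We put $\ell_J(w)=\ell(v)$. We will use the following standard lemma, due to Deodhar.

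\begin{lemma}\label{lem:deodhar}
Let $J\subseteq S$ and $r\in S$, and let $d$ be the shortest element of the double coset $W_Jd\langle r\rangle$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $dr=r'd$ for some $r'\in J$;
\item[(b)] $dr$ is the shortest element of $W_Jdr$. In this case $(v,i)\mapsto vdr^i$ is a bijection from $W_J\times\{0,1\}$ onto the double coset, and $\ell(vdr^i)=\ell(v)+\ell(d)+i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $dr$ is not shortest in $W_Jdr$, then $r'dr<dr$ for some $r'\in J$. Since $r'd>d$ and $dr>d$, the exchange condition gives $r'd=dr$. If $dr$ is shortest in $W_Jdr$, then this coset differs from $W_Jd$, and (b) follows.
\end{proof}

For $s,r\in S$, define graphs $L_s$ and $R_r$ on the vertex set $W$:
\begin{itemize}
\item $L_s$ has an edge $w\to sw$ for every $w$, and a loop at $w$ whenever $sw<w$;
\item $R_r$ has an edge $w\to wr$ for every $w$, and a loop at $w$ whenever $wr<w$.
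\end{itemize}
On each coset $\{w,sw\}$, the graph $L_s$ is a copy of $F$, with the shorter element as the vertex $0$. The same holds for $R_r$ on $\{w,wr\}$. Applying $\iota$ and $\nu$ on each coset gives isometries
\[
  \iota_s:\one\to L_s\otimes L_s,\qquad\nu_s:L_s\to L_s\otimes L_s .
\]

We define unitaries $c_r^{L_s}:L_s\otimes R_r\to R_r\otimes L_s$ on one double coset $\langle s\rangle d\langle r\rangle$ at a time, using Lemma~\ref{lem:deodhar} with $J=\{s\}$.
\begin{itemize}
\item In case (a), the double coset has two elements and both graphs restrict to $F$. Here we use the unitary $c$.
\item In case (b), the double coset is $\{0,1\}\times\{0,1\}$. The graph $L_s$ is $F$ in the first coordinate and $R_r$ is $F$ in the second. Here we use the \emph{flip}
\[
  (i,j)\,(i',j)\,(i',j')\ \mapsto\ (i,j)\,(i,j')\,(i',j').
\]
\end{itemize}
Let $\cZ$ be the commutant of the family $(R_r)_{r\in S}$. We have just made each $L_s$ an object of $\cZ$.

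\begin{lemma}\label{lem:quadratic}
In $\cZ$, the object $L_s$ is self-conjugate and $L_s\otimes L_s\cong\one\oplus L_s$.
\end{lemma}

\begin{proof}
The maps $\iota_s$ and $\nu_s$ are flat. On a double coset of type (a) this is Lemma~\ref{lem:fib}. On one of type (b) it holds because they act only on the first coordinate. The identities of Lemma~\ref{lem:fib} hold coset by coset. So $(\iota_s,\nu_s)$ is a unitary from $\one\oplus L_s$ to $L_s\otimes L_s$, and $\varphi^{1/2}\iota_s$ solves the conjugate equations.
\end{proof}

\begin{lemma}\label{lem:simple}
If $s_1\cdots s_k$ is a reduced word, possibly empty, then the object $L_{s_1}\otimes\cdots\otimes L_{s_k}$ of $\cZ$ has endomorphism algebra $\CC$. There are no nonzero morphisms between the objects attached to reduced words for different elements of $W$.
\end{lemma}

\begin{proof}
Suppose that a flat morphism $f:A\to B$ vanishes on the row $A(x,\cdot)$. Then $f\otimes1$ vanishes on the row $x$ of $A\otimes R_r$. By flatness, $1\otimes f$ vanishes on the row $x$ of $R_r\otimes A$. This row contains $R_r(x,xr)\otimes A(xr,\cdot)$, so $f$ vanishes on $A(xr,\cdot)$. Since $S$ generates $W$, a flat morphism is therefore determined by its restriction to the row $e$.

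For a reduced word, the object $L_{s_1}\otimes\cdots\otimes L_{s_k}$ has exactly one path starting at $e$, because each step increases the length and no loop is available. This path ends at $(s_1\cdots s_k)^{-1}$. Both claims follow.
\end{proof}

\subsection{The braid relations}

Fix distinct $s,t\in S$ with $m=m_{st}\in\{2,3\}$. Put $J=\{s,t\}$ and $A=(L_s\otimes L_t)^{\otimes m}$. For a closed path $P$ in $A$, let $n(P)$ be the number of loops in $P$. It is even, since every other step changes the parity of the length. Define $\xi:\one\to A$ in $\cV(W)$ by
\begin{equation}\label{eq:xi}
  \xi(w)=\varphi^{-\ell_J(w)}\sum_P\kappa_{n(P)}\,P ,
\end{equation}
where $P$ runs over the closed paths based at $w$. This map is bounded. It is nonzero because the path without loops is closed.

\begin{proposition}\label{prop:flat}
The map $\xi$ is flat.
\end{proposition}

\begin{proof}
Fix $r\in S$. The flatness equation for $R_r$ splits over the double cosets $W_Jd\langle r\rangle$, and we treat the two cases of Lemma~\ref{lem:deodhar}.

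In case (b), the double coset is $W_J\times\{0,1\}$. The graphs $L_s$ and $L_t$ act on the first coordinate and $R_r$ acts on the second. Every factor of $c_r^A$ is a flip. The coefficients in \eqref{eq:xi} do not depend on the second coordinate, so the equation holds.

In case (a), the map $v\mapsto vd$ shifts lengths by a constant and carries right multiplication by $r'$ to right multiplication by $r$. It therefore identifies the graphs, the unitaries and the map $\xi$ on $W_J$ with those on $W_Jd$. So we may assume that $W=W_J$ and $r\in J$. The argument below applies to alternating words beginning with either letter, so we may also assume that $r=s$.

Write $w\in W$ as a pair $(C,i)$, where $C=w\langle s\rangle$, and $i=0$ or $1$ according as $w$ is the shorter or the longer element of $C$. Then $\ell(w)=\ell(C)+i$, where $\ell(C)$ is the minimal length in $C$. The graph $R_s$ is $F$ in the coordinate $i$. There are two kinds of left step with a letter $a\in J$ from the coset $C$.
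\begin{itemize}
\item If $aC=C$, we call the step \emph{active}. Here $L_a$ is $F$ in the coordinate $i$, and $c_s^{L_a}$ is $c$.
\item If $aC\neq C$, we call the step \emph{passive}. It leaves $i$ unchanged. It either moves to $aC$ or, if $\ell(aC)<\ell(C)$, may be a loop. Here $c_s^{L_a}$ is the flip.
\end{itemize}
The \emph{shadow} of a path in $A$ is its sequence of cosets. Consider a shadow with $k$ active steps and $n_0$ passive loops. The paths with this shadow correspond to the paths in $F^{\otimes k}$. The unitary $c_s^A$ preserves shadows, and on this shadow it acts as $c^{F^{\otimes k}}$. So it suffices to prove, for each closed shadow, that the corresponding component $\one\to F^{\otimes k}$ of $\xi$ is flat. Up to a constant, this component gives the coefficient $\varphi^{-i}\kappa_{n_0+n}$ to a closed path at $i$ with $n$ loops. By Lemma~\ref{lem:three}, we only need to show that
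\begin{equation}\label{eq:cases}
  (k,n_0)\in\{(2,0),(2,2),(3,3)\}.
\end{equation}

If $m=2$, then $s$ is always active and $t$ is always passive, so $k=2$. In a closed shadow, either both $t$-steps are loops or neither is. This gives \eqref{eq:cases}.

If $m=3$, the cosets are $C_0=\{e,s\}$, $C_1=\{t,ts\}$ and $C_2=\{st,sts\}$. Record the state of a shadow as its current coset together with the next letter. The possible transitions are those of the hexagon
\[
  (C_2,t)\Rightarrow(C_2,s)\to(C_1,t)\to(C_0,s)\Rightarrow(C_0,t)\to(C_1,s)\to(C_2,t),
\]
in which the double arrows are the active steps, together with the two passive loops
\[
  (C_2,s)\to(C_2,t),\qquad(C_1,t)\to(C_1,s).
\]
Every closed walk passes through $(C_2,t)$. The walks that return there for the first time have length $2$, $4$ or $6$, and their values of $(k,n_0)$ are $(1,1)$, $(1,1)$ and $(2,0)$, respectively. So a closed shadow of length six splits cyclically as $6$, as $4+2$ or as $2+2+2$. These give exactly the three cases in \eqref{eq:cases}.
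\end{proof}

\begin{corollary}\label{cor:braid}
In $\cZ$ we have $L_s\otimes L_t\cong L_t\otimes L_s$ if $m_{st}=2$, and $L_s\otimes L_t\otimes L_s\cong L_t\otimes L_s\otimes L_t$ if $m_{st}=3$.
\end{corollary}

\begin{proof}
Let $B$ and $B'$ be the two sides. Since $L_s$ and $L_t$ are self-conjugate, $A=B\otimes\overline{B'}$. By Frobenius reciprocity, $\xi$ gives a nonzero morphism $B'\to B$. Both objects have endomorphism algebra $\CC$ by Lemma~\ref{lem:simple}, so a multiple of this morphism is unitary.
\end{proof}

\begin{example}
In type $A_2$, the only closed path at $e$ is the one without loops, so $\|\xi(e)\|=1$. At the longest element there are $1$, $3$, $4$ and $1$ closed paths with $0$, $2$, $4$ and $6$ loops. Flatness forces $\|\xi(w)\|$ to be constant, and indeed $1+3\varphi+4\varphi^2+\varphi=\varphi^6$.
\end{example}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
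Let $(W,S)$ be a simply laced Coxeter system. There is a rigid $C^*$-tensor category $\cH(W)$ with simple unit, whose simple objects $T_w$ are indexed by $w\in W$ and satisfy
\[
  T_s\otimes T_w\cong\begin{cases}T_{sw}&\text{if }sw>w,\\T_{sw}\oplus T_w&\text{if }sw<w,\end{cases}
  \qquad\overline{T_w}\cong T_{w^{-1}},\qquad d(T_w)=\varphi^{\ell(w)} .
\]
If $W$ is finite, then $\cH(W)$ is a unitary fusion category of rank $|W|$ and global dimension $\sum_w\varphi^{2\ell(w)}$.
\end{theorem}

\begin{proof}
For each $w$, choose a reduced word $s_1\cdots s_k$ and put $T_w=L_{s_1}\otimes\cdots\otimes L_{s_k}\in\cZ$. Any two reduced words for $w$ are related by braid moves \cite[Theorem~3.3.1]{BB}, and pairs with $m_{st}=\infty$ contribute no moves. So by Corollary~\ref{cor:braid}, $T_w$ is independent of the choice up to unitary isomorphism. By Lemma~\ref{lem:simple}, the $T_w$ are simple and pairwise non-isomorphic.

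Let $\cH(W)$ be the full subcategory of $\cZ$ whose objects are isomorphic to finite direct sums of the $T_w$. It is closed under subobjects. If $sw>w$, then $T_s\otimes T_w\cong T_{sw}$. If $sw<w$, then Lemma~\ref{lem:quadratic} gives
\[
  T_s\otimes T_w\cong L_s\otimes L_s\otimes T_{sw}\cong T_{sw}\oplus T_w .
\]
Hence $\cH(W)$ is closed under tensor products. Each $L_s$ is self-conjugate, so $T_w$ has the conjugate $T_{w^{-1}}$. Finally, $d(T_s)^2=1+d(T_s)$ gives $d(T_s)=\varphi$, and dimension is multiplicative.
\end{proof}

For instance, $\cH(S_4)$ has rank $24$ and global dimension $60\varphi^6$.

\section{Structure of the golden Hecke category}
\label{sec:structure}

\subsection{Subcategories}

\begin{proposition}
The full tensor subcategories of $\cH(W)$ that are closed under conjugates, direct sums and subobjects are those spanned by $\{T_w\mid w\in W_J\}$ for $J\subseteq S$. The category $\cH(W)$ has no nontrivial invertible objects and no nontrivial gradings. If $W$ is finite and irreducible, then $\cH(W)$ is not a nontrivial Deligne product.
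\end{proposition}

\begin{proof}
Suppose that such a subcategory contains $T_w$, and that $sw<w$. The object $T_w\otimes\overline{T_w}$ contains $T_s\otimes T_s$, and hence $T_s$. Also $T_s\otimes T_w$ contains $T_{sw}$. By induction, the subcategory contains $T_r$ for every letter $r$ of a reduced word for $w$. This proves the first claim.

Only $T_e$ has dimension one. Each $T_s$ is a summand of $T_s\otimes T_s$, so it has trivial degree in any grading. In a Deligne product decomposition, the factors correspond to complementary subsets of $S$. We then have $T_{st}\cong T_{ts}$, and so $st=ts$, whenever $s$ and $t$ lie in different subsets. If $W$ is irreducible, one of the subsets must be empty.
\end{proof}

\subsection{The orbit space of the crystal groupoid as a principal graph}

Let $K$ be simply laced, with maximal torus $T$, Weyl group $W$ and longest element $w_0$. By \cite[\S4.2--4.3]{SY}, the orbits of $\cG(K)$ are the classes $[b_w(\infty)]$ with $w\in W$, and $[b_v(\infty)]$ lies in the closure of $[b_w(\infty)]$ exactly when $v\leq w$.

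\begin{proposition}\label{prop:bruhat}
The multiplicity $N(v,w)$ of $T_{w_0v}$ in $T_{w_0}\otimes T_w$ is nonzero if and only if $v\leq w$.
\end{proposition}

\begin{proof}
We use induction on $\ell(w)$, starting from $N(v,e)=\delta_{v,e}$. Choose $s$ with $ws<w$. Taking conjugates in Theorem~\ref{thm:main} shows that $T_{w_0x}\otimes T_s$ is $T_{w_0xs}$ if $xs<x$, and is $T_{w_0xs}\oplus T_{w_0x}$ if $xs>x$. Hence
\[
  N(v,w)=\begin{cases}N(vs,ws)&\text{if }vs<v,\\N(vs,ws)+N(v,ws)&\text{if }vs>v.\end{cases}
\]
Now apply the lifting property \cite[Proposition~2.2.7]{BB}. In the first case, $v\leq w$ is equivalent to $vs\leq ws$. In the second case, it is equivalent to $v\leq ws$, and this is implied by $vs\leq ws$.
\end{proof}

The recursion shows that $N(v,w)$ is the value at $1$ of the polynomial $\widetilde R_{v,w}$ from Kazhdan--Lusztig theory \cite[\S5.3]{BB}.

\begin{corollary}\label{cor:subfactor}
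There is an irreducible hyperfinite subfactor of finite depth and index $\varphi^{\dim K/T}$ with even part $\cH(W)$ and the following principal graph. The odd vertices and the even vertices are each indexed by the orbits of $\cG(K)$. An odd vertex is joined to an even one if and only if the first orbit lies in the closure of the second.
\end{corollary}

\begin{proof}
By Popa's theorems \cite{Popa94,Popa95}, a simple object $Y$ of a unitary fusion category determines an irreducible hyperfinite subfactor of finite depth and index $d(Y)^2$. Its even part is generated by $\overline Y\otimes Y$, and its principal graph is the component of the unit in the bipartite graph of tensoring by $Y$. Take $Y=T_{w_0}$, so that $d(Y)^2=\varphi^{2\ell(w_0)}=\varphi^{\dim K/T}$. Label the even vertices by $T_w$ and the odd ones by $T_{w_0v}$. Proposition~\ref{prop:bruhat} gives the edges. The graph is connected, since $e\leq w$ and $w\leq w$ for all $w$.
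\end{proof}

\subsection{Property (T)}

Popa and Vaes \cite{PV} attach to a rigid $C^*$-tensor category a $C^*$-completion $C_u$ of its fusion algebra, on which the dimension function is a character. The category has property~(T) exactly when $C_u$ contains a nonzero projection $z$ with $Yz=d(Y)z$ for every simple object $Y$. The following proof is the angle argument of \cite{DJ,Kas}.

\begin{corollary}\label{cor:T}
Suppose that $m_{st}\in\{2,3\}$ for all distinct $s,t$, and that the Coxeter graph is connected, with adjacency matrix of norm $\Lambda<\sqrt5$. Then $\cH(W)$ has property~(T). This applies to the affine types $\widetilde A_n$ $(n\geq2)$, $\widetilde D_n$ and $\widetilde E_n$, for which $\Lambda=2$.
\end{corollary}

\begin{proof}
The elements $f_s=(\varphi-T_s)/\sqrt5$ are projections in $C_u$. If $m_{st}=2$, then $f_s$ and $f_t$ commute, so $f_sf_t+f_tf_s\geq0$. If $m_{st}=3$, the braid relation becomes
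\[
  f_sf_tf_s-\tfrac15f_s=f_tf_sf_t-\tfrac15f_t .
\]
This element is self-adjoint and is unchanged on multiplication by $f_s$ or $f_t$. So it equals $\frac45f$ for a projection $f\leq f_s,f_t$. The projections $f_s'=f_s-f$ and $f_t'=f_t-f$ satisfy $f_s'f_t'f_s'=\frac15f_s'$, whence $\|f_s'f_t'\|\leq5^{-1/2}$. Let $(a_s)$ be a positive eigenvector of the adjacency matrix for the eigenvalue $\Lambda$. Then
\[
  f_sf_t+f_tf_s\ \geq\ f_s'f_t'+f_t'f_s'\ \geq\ -\frac1{\sqrt5}\Bigl(\frac{a_t}{a_s}f_s+\frac{a_s}{a_t}f_t\Bigr).
\]
Summing over the edges shows that $D=\sum_sf_s$ satisfies $D^2\geq(1-\Lambda/\sqrt5)D$. The dimension character vanishes on $D$, so $0$ is an isolated point of the spectrum of $D$. The corresponding spectral projection $z$ is nonzero and is annihilated by every $f_s$. Hence $T_wz=\varphi^{\ell(w)}z$ for all $w$.
\end{proof}

\begin{thebibliography}{BMPS12}

\bibitem[AH99]{AH} M.~Asaeda and U.~Haagerup, \emph{Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$}, Comm. Math. Phys. \textbf{202} (1999), 1--63.

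\bibitem[BV09]{BV} T.~Banica and R.~Vergnioux, \emph{Growth estimates for discrete quantum groups}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{12} (2009), 321--340.

\bibitem[BMPS12]{BMPS} S.~Bigelow, S.~Morrison, E.~Peters and N.~Snyder, \emph{Constructing the extended Haagerup planar algebra}, Acta Math. \textbf{209} (2012), 29--82.

\bibitem[BJ97]{BJ} D.~Bisch and V.~Jones, \emph{Algebras associated to intermediate subfactors}, Invent. Math. \textbf{128} (1997), 89--157.

\bibitem[BB05]{BB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter groups}, Grad. Texts in Math. 231, Springer, 2005.

\bibitem[BG14]{BG} K.~A.~Brown and P.~Gilmartin, \emph{Hopf algebras under finiteness conditions}, Palest. J. Math. \textbf{3} (2014), 356--365.

\bibitem[Dey26]{Dey} A.~Dey, \emph{Triangular decomposition of the crystal lattice of quantized function algebras: exceptional types}, arXiv:2603.21868.

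\bibitem[DJ02]{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem[EM22]{EM} C.~Edie-Michell, \emph{A complete classification of unitary fusion categories tensor generated by an object of dimension $\frac{1+\sqrt5}{2}$}, Int. Math. Res. Not. IMRN (2022).

\bibitem[GP22]{GP} M.~Giri and A.~K.~Pal, \emph{Quantized function algebras at $q=0$: type $A_n$ case}, arXiv:2203.14665.

\bibitem[Hum90]{Hum} J.~E.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem[Izu01]{Izumi} M.~Izumi, \emph{The structure of sectors associated with Longo--Rehren inclusions. II. Examples}, Rev. Math. Phys. \textbf{13} (2001), 603--674.

\bibitem[IMP16]{IMP} M.~Izumi, S.~Morrison and D.~Penneys, \emph{Quotients of $A_2*T_2$}, Canad. J. Math. \textbf{68} (2016), 999--1022.

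\bibitem[Kas11]{Kas} M.~Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. \textbf{5} (2011), 445--477.

\bibitem[KS23]{KS} J.~Krajczok and P.~M.~So{\l}tan, \emph{The quantum disk is not a quantum group}, J. Topol. Anal. \textbf{15} (2023), 401--411.

\bibitem[Liu15]{Liu} Z.~Liu, \emph{Composed inclusions of $A_3$ and $A_4$ subfactors}, Adv. Math. \textbf{279} (2015), 307--371.

\bibitem[MY23]{MY} M.~Matassa and R.~Yuncken, \emph{Crystal limits of compact semisimple quantum groups as higher-rank graph algebras}, J. Reine Angew. Math. \textbf{802} (2023), 173--221.

\bibitem[MPS17]{MPS} S.~Morrison, E.~Peters and N.~Snyder, \emph{Categories generated by a trivalent vertex}, Selecta Math. \textbf{23} (2017), 817--868.

\bibitem[NT13]{NT} S.~Neshveyev and L.~Tuset, \emph{Compact quantum groups and their representation categories}, Cours Sp\'ecialis\'es 20, Soc. Math. France, 2013.

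\bibitem[Ocn88]{Ocn} A.~Ocneanu, \emph{Quantized groups, string algebras and Galois theory for algebras}, in: Operator algebras and applications, Vol.~2, London Math. Soc. Lecture Note Ser. 136, 1988, 119--172.

\bibitem[Pop94]{Popa94} S.~Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. \textbf{172} (1994), 163--255.

\bibitem[Pop95]{Popa95} S.~Popa, \emph{An axiomatization of the lattice of higher relative commutants of a subfactor}, Invent. Math. \textbf{120} (1995), 427--445.

\bibitem[PV15]{PV} S.~Popa and S.~Vaes, \emph{Representation theory for subfactors, $\lambda$-lattices and $C^*$-tensor categories}, Comm. Math. Phys. \textbf{340} (2015), 1239--1280.

\bibitem[SY26]{SY} A.~Sims and R.~Yuncken, \emph{The crystal groupoid of a compact semisimple Lie group and its flag varieties}, arXiv:2610.01208.

\bibitem[Wor87]{Wor} S.~L.~Woronowicz, \emph{Compact matrix pseudogroups}, Comm. Math. Phys. \textbf{111} (1987), 613--665.

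\end{thebibliography}

\end{document}
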